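\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F_m}
\newcommand{\M}{\mathcal M_m}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfp}{\mathsf p}
\newcommand{\dd}{\mathbf d}
\allowdisplaybreaks

\begin{document}
\title{Solutions of unbounded mass for the Gelfand problem\\ in planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem
\[
-\Delta u=\lambda e^u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
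\]
in a smooth bounded planar domain, with no bound on the mass $\lambda\int_\Omega e^u$. We determine all limits of $u_\lambda/|\log\lambda|$ as $\lambda\to0$. They are exactly the Green potentials $U\le1$ of compactly supported nonnegative measures for which $(\partial_zU)^2$ is holomorphic. Each nonzero limit is attained by solutions that exist for all small $\lambda$ and have a number of bubbles of order $|\log\lambda|$. In a multiply connected domain, it follows that the largest mass of a solution is $(\mathcal C(\Omega)+o(1))|\log\lambda|$, where $\mathcal C(\Omega)$ is the least capacity of a continuum separating the boundary components. Solutions of maximal mass converge to the potential of a Jenkins--Strebel differential.

\vspace{.2cm}
\emph{\bfseries Keywords:} Liouville equation, unbounded mass, Lyapunov--Schmidt reduction, quadratic differentials

\vspace{.2cm}
\emph{\bfseries 2020 Mathematics Subject Classification:} 35J61, 35B40, 35B44, 30F30
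\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^2\simeq\mathbb C$ be a smooth bounded domain with boundary components $\gamma_0,\dots,\gamma_g$. For $\lambda>0$, we consider the Gelfand problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u=\lambda e^u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Its solutions are the critical points in $H^1_0(\Omega)$ of
\[
J_\lambda(u)=\frac12\int_\Omega|\nabla u|^2\,dx-\lambda\int_\Omega e^u\,dx.
\]
We call $\rho(u)=\lambda\int_\Omega e^u\,dx$ the mass of $u$, and we write $\Lambda=\log(1/\lambda)$.

Nagasaki and Suzuki~\cite{NS} proved that every sequence of solutions with $\lambda\to0$ has a subsequence with one of three behaviors. The mass tends to $0$ and $u\to0$; or the mass tends to $8\pi m$ and $u$ blows up at $m$ points; or the mass tends to infinity and $u\to+\infty$ throughout $\Omega$.

The second alternative is well understood. Solutions with $m$ bubbles were constructed by Baraket and Pacard~\cite{BP}, Esposito et al.~\cite{EGP} and del Pino et al.~\cite{DKM}. By~\cite{DKM}, they exist for each $m$ when $\Omega$ is multiply connected. Chen and Lin~\cite{CL} computed the degree of the associated mean field equation. There are parallel constructions for an exponential Neumann condition~\cite{DDM} and for the bilaplacian in dimension four~\cite{CMM}. Recently, Chen, Chen and Deng~\cite{CCD} treated an exponential biharmonic Neumann problem and also obtained local uniqueness and the Morse index. In all of these constructions, $m$ is fixed before the small parameter tends to zero.

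Much less is known about the third alternative. It occurs for radial solutions in an annulus~\cite{GG}. Kowalczyk, Pistoia and Vaira~\cite{KPV} showed that every doubly connected domain carries, for a suitable sequence $\lambda_n\to0$, solutions with mass of order $|\log\lambda_n|$ that concentrate along a closed curve. For steady states of unbounded mass in the Keller--Segel system, see~\cite{PV,BCR}. To our knowledge, the possible limits, the largest possible mass, and the existence of solutions with mass of order $\Lambda$ in domains of higher connectivity were all open. We settle these three questions.

To state the results, let
\[
G(x,y)=\frac1{2\pi}\log\frac1{|x-y|}+H(x,y)
\]
be the Dirichlet Green function of $\Omega$. For a positive measure $\nu$, set
\[
G\nu=\int G(\cdot,y)\,d\nu(y),\qquad I(\nu)=\int G\nu\,d\nu=\int_\Omega|\nabla G\nu|^2\,dx .
\]
Let $\M=\{\xi\in\Omega^m:\xi_i\ne\xi_j\text{ for }i\neq j\}$, and let $\nu_\xi$ be the uniform probability measure on $\xi_1,\dots,\xi_m$. The interaction function is
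\[
\F(\xi)=\frac12\sum_{i=1}^m\mathcal R_i(\xi),\qquad
\mathcal R_i(\xi)=H(\xi_i,\xi_i)+\sum_{j\ne i}G(\xi_i,\xi_j).
\]
For probability measures on $\overline\Omega$, weak convergence is metrized by
\[
\dd(\nu,\nu')=\sup\Big\{\int\psi\,d(\nu-\nu'):\operatorname{Lip}\psi\le1\Big\}.
\]

\begin{definition}
A function $U=G\nu$, where $\nu\neq0$ is a positive measure with compact support in $\Omega$, is a \emph{stationary potential} if $(\partial_zU)^2$ agrees almost everywhere with a holomorphic function. Its \emph{mass} is $\nu(\Omega)$.
\end{definition}

We will see that $\supp\nu$ is then a finite union of analytic arcs. Along each arc $U$ is constant, and it decreases with the same slope on both sides. For example, if $\omega$ is the harmonic measure of a nonempty proper union of boundary components, then $\min\{\omega,1-\omega\}$ is stationary. Our first result produces solutions near every stationary potential.

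\begin{theorem}\label{T1}
Let $U=G\nu$ be a stationary potential of mass one, and let $\theta,\eta\in(0,1)$. There exist $m_0,\lambda_0,c>0$ such that, for every $\lambda<\lambda_0$ and every integer $m$ with
\[
m_0\le m\le\frac{(1-\theta)\Lambda}{8\pi\max U},
\]
problem \eqref{P} has a solution
\[
u=\sum_{i=1}^m\Big[\log\frac1{(\delta_i^2+|x-\xi_i|^2)^2}+8\pi H(x,\xi_i)\Big]+\phi
\]
with $\dd(\nu_\xi,\nu)\le\eta$ and $\max_i\delta_i+\|\phi\|_\infty+|\rho(u)-8\pi m|\le\lambda^c$.
\end{theorem}

The next theorem shows that there are no other limits and that the upper bound on $m$ is asymptotically optimal. Convergence of functions is in $W^{1,p}_0(\Omega)$ for all $p<2$.

\begin{theorem}\label{T2}
\textup{(i)} Let $u_k$ solve \eqref{P} with $\lambda=\lambda_k$, and assume $\rho_k=\rho(u_k)\to\infty$. Along a subsequence, $u_k/\rho_k$ converges to a stationary potential $U$ of mass one, and $\max U\le\liminf\Lambda_k/\rho_k$.

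\textup{(ii)} A function $U\not\equiv0$ is the limit of $u_k/\Lambda_k$ for some sequence of solutions with $\lambda_k\to0$ if and only if it is a stationary potential with $U\le1$. In that case there are solutions $u_\lambda$, for all small $\lambda$, with $u_\lambda/\Lambda\to U$.
\end{theorem}

For $g\ge1$, call a continuum $K\subset\Omega$ \emph{separating} if $\gamma_0,\dots,\gamma_g$ lie in distinct components of $\mathbb C\setminus K$. Let $\capa(K)$ be the Dirichlet integral of its capacitary potential in $\Omega$. Define
\[
\mathcal C(\Omega)=\inf\{\capa(K):K\text{ separating}\},\qquad
M(\lambda)=\sup\{\rho(u):u\text{ solves \eqref{P}}\}.
\]

\begin{theorem}\label{T3}
If $g\ge1$, then
\[
\lim_{\lambda\to0}\frac{M(\lambda)}{\log(1/\lambda)}=\mathcal C(\Omega).
\]
The infimum $\mathcal C(\Omega)$ is attained by a graph whose capacitary potential $U_*$ is stationary. Every family of solutions with $\rho(u_\lambda)/\Lambda\to\mathcal C(\Omega)$ satisfies $u_\lambda/\Lambda\to U_*$.
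\end{theorem}

The quadratic differential $(\partial_zU_*)^2dz^2$ is the Jenkins--Strebel differential with one cylinder along each boundary component, all of the same height.

\begin{corollary}\label{C4}
Let $\Omega$ be conformally equivalent to $\{1<|z|<R\}$, and let $\omega$ be the harmonic measure of $\gamma_0$. Then $M(\lambda)/\Lambda\to8\pi/\log R$, and the limits of $u_\lambda/\Lambda$ are exactly the functions $2t\min\{\omega,1-\omega\}$ with $0\le t\le1$.
\end{corollary}

These results classify limits, not individual solutions. Our solutions are chains of bubbles, and in doubly connected domains they differ from the layer solutions of~\cite{KPV}.

The proof of Theorem~\ref{T1} has two parts. The first is a Lyapunov--Schmidt reduction that is uniform for $m=O(\Lambda)$. We split the rescaled Green operator into copies of a model operator and a matrix acting on constants, as is done for fixed $m$ in the Morse index computation of~\cite[Section~5.2]{CCD}. Testing with the dilation mode then gives an inverse bound that is polynomial in $\Lambda$, while all errors are exponentially small (Proposition~\ref{lin}).

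The second part shows that every stationary measure is a limit of critical points of $\F$ that survive perturbation (Proposition~\ref{crit}). In the spirit of the topological argument of~\cite{DKM}, we use a linking, here built from vertical trajectories of the quadratic differential. The difficulty is that stationary measures need not be isolated, so a descending flow could drift from one to another. Lemma~\ref{shell} shows that such a drift has a definite energy cost. Measures with a holomorphic Hopf differential are familiar from the theory of Heine--Stieltjes polynomials~\cite{MR} and of Ginzburg--Landau vortices~\cite{SS,Ro}. The local description in Lemma~\ref{local} is of that known type, and the length--area method is classical~\cite{St}.

Section~\ref{s2} describes stationary potentials and defines the approximate solutions. Section~\ref{s3} contains the reduction. Theorem~\ref{T1} is proved in Section~\ref{s4}, and the remaining results in Section~\ref{s5}.

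We write $d(x)=\dist(x,\partial\Omega)$ and $\nabla_i=\nabla_{\xi_i}$. Constants $C,c>0$ never depend on $\lambda$, $m$ or $\xi$; a subscript $m$ indicates an exception. The maximum principle gives
\begin{equation}\label{green}
0<G(x,y)\le\frac1{2\pi}\log\frac{\operatorname{diam}\Omega}{|x-y|},\qquad
\frac{\log d(x)}{2\pi}\le H(x,y)\le C,\qquad
|\nabla_xH(x,y)|\le\frac1{2\pi d(x)} .
\end{equation}
As $d(x)\to0$, we have (see~\cite{BF})
\begin{equation}\label{robin}
H(x,x)\to-\infty,\qquad d(x)\,\nabla_xH(x,x)\cdot\nabla d(x)\to\frac1{4\pi}.
\end{equation}
Weak convergence of measures implies convergence of their Green potentials in $W_0^{1,p}$ for $p<2$. We will also use that holomorphic functions converging in $L^{3/4}_{\rm loc}$ converge locally uniformly, since $|f|^{3/4}$ is subharmonic.

\section{Preliminaries and approximate solutions}\label{s2}

\subsection{Stationary potentials}

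\begin{lemma}\label{local}
Let $\nu\ne0$ be a finite positive measure on $\Omega$ and let $U=G\nu$. Assume that $Q=(\partial_zU)^2$ is holomorphic. Then $U$ is locally Lipschitz, and $\supp\nu$ is a locally finite union of analytic arcs on which $U$ is constant. Every level set of $U$ in $\Omega$ is a locally finite graph with no free ends.
\end{lemma}
\begin{proof}
Since $|\nabla U|^2=4|Q|$, the function $U$ is locally Lipschitz and $Q\not\equiv0$. Near a point where $Q\ne0$, choose a conformal coordinate $w=x+iy$ with $4Q\,dz^2=-dw^2$. Then $(U_x-iU_y)^2=-1$, so $U_x=0$ and $U_y=\pm1$ almost everywhere. As $U$ is superharmonic, it is a concave function of $y$. Hence, locally,
\begin{equation}\label{normal}
U=\text{const}\pm y\qquad\text{or}\qquad U=\text{const}-|y-y_0|.
\end{equation}
At a zero $p$ of order $k$, the $k+2$ horizontal rays of $Q\,dz^2$ divide a neighborhood of $p$ into sectors. Each sector is a half-disc $\{y>0\}$ in a coordinate as above. There $U$ is again a concave function of $y$ with slope $\pm1$, so after shrinking the neighborhood we have $U=U(p)\pm y$. Thus the level set through $p$ consists of the rays, and $\supp\nu$ consists of some of them.
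\end{proof}

Now let $U=G\nu$ be stationary. By Hopf's lemma, $\nabla U\neq0$ on $\partial\Omega$, so the zero set $Z$ of $Q$ is finite. The \emph{flat metric} $|\nabla U|\,|dz|$ has cone points at $Z$ and induces the usual topology on $\overline\Omega$. A \emph{vertical line} is a maximal curve in $\Omega\setminus Z$ along which $x$ is constant in the coordinates above.

\begin{lemma}\label{rect}
\textup{(i)} Up to finitely many arcs, $\Omega$ is a finite disjoint union of open sets $S_e$ with conformal coordinates $(x,y)\in(0,L_e)\times(-h_e,h_e)$. In $S_e$ we have $U=h_e-|y|$, and $\nu=2\,dx$ on $\{y=0\}$. In particular,
\[
\nu(\Omega)=2\sum_eL_e,\qquad I(\nu)=2\sum_eL_eh_e .
\]
\textup{(ii)} If $U'$ is stationary and $|\nabla U'|=|\nabla U|$ almost everywhere, then $U'=U$.

\noindent\textup{(iii)} Lift $U$ and a vertical segment of $S_e$ to the universal cover of $\Omega$. The two halves $\{y<0\}$ and $\{y>0\}$ of the lifted segment lie in different components of $\{\widetilde U<h_e\}$.
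\end{lemma}
\begin{proof}
(i) By \eqref{normal}, $U$ is concave with slope $\pm1$ along each vertical line. Since $U$ is bounded, the line has finite length, and its ends lie in $Z\cup\partial\Omega$. Only finitely many lines end in $Z$. On every other line, $U=h-|y|$ for some $h$, so the line meets $\supp\nu$ exactly once.

Remove from $\supp\nu$ the finitely many points that lie in $Z$ or on exceptional lines, and one point of each remaining closed curve. What is left is a finite union of open arcs $e$, and the vertical lines through $e$ form $S_e$. The removed points carry no mass because $U$ is Lipschitz.

(ii) We have $|Q'|=|Q|$, so $Q'/Q$ is a constant of modulus one. It is positive on $\partial\Omega$, where both gradients are normal. Hence $Q'=Q$. On each nonexceptional vertical line, both potentials are concave, have slope $\pm1$ and vanish at the ends. They therefore coincide.

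(iii) We first show that no level set of $\widetilde U$ contains a Jordan curve. Suppose that $\widetilde U=h$ on the boundary of a disc $D$. The function $\widetilde U$ is superharmonic and is not constant on any open set, so $t=\max_D\widetilde U>h$. The set $D\cap\{\widetilde U=t\}$ is a compact graph with no free ends, so it contains a Jordan curve. Inside this curve $\widetilde U\ge t$ by the minimum principle. Thus $\widetilde U\equiv t$ there, a contradiction.

If (iii) failed, some Jordan curve would meet $\{\widetilde U=h_e\}$ at exactly one point and cross it there. The part of the level set inside the curve would be a finite graph with only one free end. Such a graph contains a Jordan curve, which is impossible.
\end{proof}

A closed trajectory of a holomorphic quadratic differential is a shortest curve in its free homotopy class~\cite[\S17]{St}. We use this in the following form. If $\alpha$ is a closed level curve of $U$ that avoids $Z\cup\supp\nu$, then
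\begin{equation}\label{length}
\int_\beta|\nabla U|\,ds\ge\int_\alpha|\nabla U|\,ds\qquad\text{for every closed curve $\beta$ homotopic to $\alpha$ in $\Omega$.}
\end{equation}

Let $t_1<\dots<t_N$ be the values of $U$ on $Z\cup\supp\nu$, and put $t_0=0$. Then $t_N=\max U$. Each band $\{t_{j-1}<U<t_j\}$ is a finite union of cylinders foliated by smooth level curves. Set
\begin{equation}\label{Sigma}
\tau_j=\frac{t_{j-1}+t_j}2,\qquad \kappa=\frac14\min_j(t_j-t_{j-1}),\qquad
\Sigma=\bigcup_{j=1}^N\{|U-\tau_j|\le\kappa\}.
\end{equation}
The set $\Sigma$ is a compact subset of $\Omega\setminus(Z\cup\supp\nu)$.

\begin{lemma}\label{rigid}
Assume $\nu(\Omega)=1$. There is $\eta_0>0$ with the following property. Let $U'=G\nu'$ be stationary of mass one, with $\dd(\nu',\nu)\le\eta_0$. If
\[
\nu'(\operatorname{int}\Sigma)=0,\qquad \nu'\{U>\tau_j\}=\nu\{U>\tau_j\}\quad(1\le j\le N),\qquad I(\nu')\le I(\nu),
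\]
then $\nu'=\nu$.
\end{lemma}
\begin{proof}
The difference $U'-U$ is harmonic in $\operatorname{int}\Sigma$. If $\eta_0$ is small, it is small in $L^1$, and hence small in $C^1$ near $\{U=\tau_j\}$. So each component of $\{U=\tau_j\}$ is homotopic in $\operatorname{int}\Sigma$ to a regular closed level curve $\alpha$ of $U'$. The integral $\int_\alpha|\nabla U'|\,ds$ is the absolute value of the flux of $\nabla U'$ through that component. By \eqref{length} for $U'$ and the divergence theorem,
\[
\int_{\{U=t\}}|\nabla U'|\,ds\ge\nu'\{U>\tau_j\}=\nu\{U>\tau_j\},\qquad t_{j-1}<t<t_j .
\]
The coarea formula gives
\[
\int_\Omega|\nabla U|\,|\nabla U'|\,dx\ge\sum_j(t_j-t_{j-1})\,\nu\{U>\tau_j\}=\int U\,d\nu=I(\nu).
\]
Thus $\int_\Omega(|\nabla U'|-|\nabla U|)^2\le I(\nu')-I(\nu)\le0$, and Lemma~\ref{rect}(ii) applies.
\end{proof}

\subsection{The model bubble and its linearization}
On $\R^2$, set
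\[
q(y)=\frac8{(1+|y|^2)^2},\qquad z_0=\frac{1-|y|^2}{1+|y|^2},\qquad z_l=\frac{y_l}{1+|y|^2}\quad(l=1,2),
\]
and let $\mathscr Lk=\frac1{2\pi}\log\frac1{|\cdot|}*k$. We have $-\Delta z_l=qz_l$ and $\int qz_l=0$ for $l=0,1,2$. Comparing limits at infinity gives
\begin{equation}\label{modes}
\mathscr L(qz_0)=z_0+1,\qquad \mathscr L(qz_l)=z_l\quad(l=1,2).
\end{equation}
The bounded solutions of $-\Delta f=qf$ are the linear combinations of $z_0,z_1,z_2$; they correspond to the first spherical harmonics on $\mathbb S^2$.

Fix a nonzero smooth radial function $\zeta_*\ge0$ supported in the unit disc, and put $\zeta=(\zeta_1,\zeta_2)=y\,\zeta_*(y)$. Then $\int\zeta z_0=0$, and the matrix $(\int\zeta_lz_k)_{l,k=1,2}$ is a positive multiple of the identity. We write $\|\cdot\|_q$ for the norm of $L^2(\R^2,q\,dy)$.

\begin{lemma}\label{model}
Let $f\in L^2(q\,dy)$, $c\in\R^2$ and $a\in\R$. Set $k=qf+c\cdot\zeta$ and $v=f-\mathscr Lk-a$. Then
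\[
\Big|\int k\Big|\le C\|v\|_q,\qquad \|f\|_q+|c|\le C\Big(\|v\|_q+|a|+\Big|\int\zeta f\Big|\Big).
\]
\end{lemma}
\begin{proof}
By \eqref{modes}, $\int qz_0v=-\int k$. This proves the first bound.

The map $(f,c)\mapsto(f-\mathscr Lk,\int\zeta f)$ is a compact perturbation of the identity on $L^2(q\,dy)\times\R^2$. It is therefore enough to show that it is injective. If $(f,c)$ lies in its kernel, testing with $qz_1$ and $qz_2$ gives $c=0$, and the first bound gives $\int qf=0$. So $f=\mathscr L(qf)$ is a bounded solution of $-\Delta f=qf$ that tends to zero at infinity. Hence $f\in\operatorname{span}\{z_1,z_2\}$, and $\int\zeta f=0$ forces $f=0$.
\end{proof}

\subsection{Construction of the approximate solution}\label{s23}
Fix $A,d_0>0$ and $\vartheta\in(0,\frac12)$. Let $\lambda$ be small, let $m\le A\Lambda$, and define
\[
\mathcal D=\big\{\xi\in\M:\ d(\xi_i)>d_0,\ \ |\xi_i-\xi_j|>\Lambda^{-3},\ \ 8\pi\mathcal R_i(\xi)<(1-\vartheta)\Lambda\ \text{ for all }i,\ j\neq i\big\}.
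\]
Here and in Section~\ref{s3}, $\sfe$ denotes any quantity bounded by $Ce^{-c\Lambda}$, and $\sfp$ any quantity bounded by $C\Lambda^C$. The constants depend only on $\Omega,A,d_0,\vartheta$. Note that $\sfp\,\sfe=\sfe$.

For $\xi\in\mathcal D$, set
\[
\delta_i^2=\frac\lambda8e^{8\pi\mathcal R_i(\xi)},\qquad
W_i(x)=\frac1{\delta_i^{2}}\,q\Big(\frac{x-\xi_i}{\delta_i}\Big),\qquad
\zeta_{il}(x)=\frac1{\delta_i^{2}}\,\zeta_l\Big(\frac{x-\xi_i}{\delta_i}\Big),
\]
and let $W=\sum_iW_i$ and $V=GW$. We have $c\sqrt\lambda\le\delta_i\le\lambda^{\vartheta/2}$. By \eqref{green} and the Cauchy--Schwarz inequality,
\begin{equation}\label{tails}
\int_\Omega G(x,x')^2W_i(x')\,dx'\le\sfp,\qquad
\int_{|x'-\xi_i|>\sqrt{\delta_i}}\big(1+G(x,x')\big)W_i(x')\,dx'=\sfe,
\end{equation}
uniformly for $x\in\Omega$. In particular, $\|V\|_\infty\le\sfp$.

\begin{lemma}\label{approx}
Let $r=\Lambda^{-4}$ and $\psi_i=8\pi H(\cdot,\xi_i)+8\pi\sum_{j\ne i}G(\cdot,\xi_j)$. Then
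\begin{equation}\label{inner}
V=-2\log(\delta_i^2+|x-\xi_i|^2)+\psi_i(x)+\sfe\quad\text{in }B_{2r}(\xi_i),\qquad
|\nabla\psi_i|\le C\Lambda^4\quad\text{in }B_{2r}(\xi_i).
\end{equation}
The residual $E=\lambda e^V-W$ satisfies $\|E\|_{L^1}+\|G|E|\,\|_\infty=\sfe$.
\end{lemma}
\begin{proof}
The maximum principle gives
\begin{equation}\label{proj}
GW_i=-2\log(\delta_i^2+|x-\xi_i|^2)+8\pi H(x,\xi_i)+O(\delta_i^2)\quad\text{in }\Omega.
\end{equation}
For $|x-\xi_i|\ge r/2$, the right-hand side equals $8\pi G(x,\xi_i)+\sfe$. Together with the separation of the points, this proves \eqref{inner}.

Since $\psi_i(\xi_i)=8\pi\mathcal R_i$, the choice of $\delta_i$ gives
\[
\lambda e^V=W_i\exp\big(O(\Lambda^4|x-\xi_i|)+\sfe\big)\quad\text{in }B_r(\xi_i).
\]
Outside these discs, $V=8\pi\sum_jG(\cdot,\xi_j)+\sfe$, and the sum is harmonic. By the maximum principle, $V\le(1-\vartheta)\Lambda+C\log\Lambda$ there, so $\lambda e^V=\sfe$. Therefore
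\[
|E|\le\sfe\,(1+W)+C\sum_iW_i\mathbf 1_{\{|x-\xi_i|>\sqrt{\delta_i}\}},
\]
and \eqref{tails} completes the proof.
\end{proof}

\section{Finite-dimensional reduction}\label{s3}

\subsection{The projected linear problem}

\begin{proposition}\label{lin}
Let $\lambda$ be small and $\xi\in\mathcal D$. For all $f\in C(\overline\Omega)$ and $b\in\R^{2m}$, the system
\begin{equation}\label{linsys}
\phi-G(W\phi)-\sum_{i,l}c_{il}\,G\zeta_{il}=f,\qquad \int_\Omega\zeta_{il}\phi\,dx=b_{il}
\end{equation}
has a unique solution $(\phi,c)\in C(\overline\Omega)\times\R^{2m}$, and $\|\phi\|_\infty+|c|\le\sfp\,(\|f\|_\infty+|b|)$.
\end{proposition}
\begin{proof}
The operator is a compact perturbation of the identity, so it suffices to prove the estimate. Let $X=\|\phi\|_\infty+|c|$. Extend $\phi$ and $G$ by zero, and put
\[
\phi_i(y)=\phi(\xi_i+\delta_iy),\qquad k_i=q\phi_i+\sum_lc_{il}\zeta_l .
\]
Then $|k_i|\le CXq$, and the first equation becomes
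\begin{equation}\label{rep}
\phi(x)=f(x)+\sum_j\int_{\R^2}G(x,\xi_j+\delta_jz)\,k_j(z)\,dz .
\end{equation}

Take $x=\xi_i+\delta_iy$ with $|y|\le\delta_i^{-1/2}$. By \eqref{tails}, the region $|z|>\delta_j^{-1/2}$ contributes $\sfe X$. For $|z|\le\delta_j^{-1/2}$,
\[
G(x,\xi_j+\delta_jz)=A_{ij}+\sfe\quad(j\ne i),\qquad
G(x,\xi_i+\delta_iz)=\frac1{2\pi}\log\frac1{|y-z|}+A_{ii}+\sfe,
\]
where $A_{ij}=G(\xi_i,\xi_j)$ and $A_{ii}=H(\xi_i,\xi_i)-\frac1{2\pi}\log\delta_i$. All entries $A_{ij}$ are bounded by $\sfp$. With $a_i=\sum_jA_{ij}\int k_j$, we obtain
\[
|\phi_i-\mathscr Lk_i-a_i|\le\|f\|_\infty+\sfe X\qquad\text{for }|y|\le\delta_i^{-1/2}.
\]
For larger $|y|$, the left-hand side is at most $\sfp X\log(2+|y|)$. Hence, for every $i$,
\[
\|\phi_i-\mathscr Lk_i-a_i\|_q\le C\|f\|_\infty+\sfe X=:Y .
\]

The first bound in Lemma~\ref{model} does not involve $a_i$. It gives $|\int k_i|\le CY$, and therefore $|a_i|\le\sfp Y$. The second bound then gives $\|\phi_i\|_q+\sum_l|c_{il}|\le\sfp\,(Y+|b|)$. Finally, apply the Cauchy--Schwarz inequality and \eqref{tails} in \eqref{rep}. This yields $X\le\sfp\,(\|f\|_\infty+|b|)+\sfe X$, and the last term can be absorbed.
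\end{proof}

\subsection{The nonlinear projected problem}

\begin{proposition}\label{nonlin}
For small $\lambda$, there are $u_\xi=V+\phi\in H^1_0(\Omega)\cap C(\overline\Omega)$ and $c\in\R^{2m}$, depending smoothly on $\xi\in\mathcal D$, such that
\begin{equation}\label{projected}
-\Delta u_\xi=\lambda e^{u_\xi}+\sum_{i,l}c_{il}\zeta_{il},\qquad \int_\Omega\zeta_{il}u_\xi\,dx=0,
\end{equation}
and $\|\phi\|_\infty+|c|+\|\lambda e^{u_\xi}-W\|_{L^1}=\sfe$.
\end{proposition}
\begin{proof}
Problem \eqref{projected} is \eqref{linsys} with
\[
f=G\big[Ee^\phi+W(e^\phi-1-\phi)\big],\qquad b_{il}=-\int_\Omega\zeta_{il}V\,dx .
\]
We have $b=\sfe$ by \eqref{inner} and the oddness of $\zeta$. Consider the ball $\|\phi\|_\infty\le s\le1$. By Lemma~\ref{approx} and Proposition~\ref{lin}, the resulting fixed point map has norm at most $\sfe+\sfp\|\phi\|_\infty^2$ and Lipschitz constant at most $\sfe+\sfp s$. For $s=\Lambda^{-C_1}$ with $C_1$ large, it is a contraction of the ball. Its fixed point satisfies $\|\phi\|_\infty+|c|=\sfe$, and the $L^1$ bound follows from Lemma~\ref{approx}.

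At the fixed point, the linearized system differs from \eqref{linsys} by an operator of norm $\sfe$, so it is invertible. The implicit function theorem and elliptic regularity give the smooth dependence on $\xi$.
\end{proof}

\subsection{The reduced energy}
Set $\mathcal K(\xi)=J_\lambda(u_\xi)$.

\begin{proposition}\label{energy}
For small $\lambda$,
\[
\mathcal K=8\pi m(\Lambda+\log8-2)-64\pi^2(\F+\Theta_0),\qquad \|\Theta_0\|_{C^1(\mathcal D)}=\sfe .
\]
If $\nabla\mathcal K(\xi)=0$, then $u_\xi$ solves \eqref{P}.
\end{proposition}
\begin{proof}
Write $u=u_\xi$. Testing \eqref{projected} with $u$ and using Proposition~\ref{nonlin}, we get
\[
\mathcal K=\int_\Omega\Big(\frac u2-1\Big)\lambda e^u\,dx=\frac12\int_\Omega VW\,dx-8\pi m+\sfe .
\]
Since $\int q=\int q\log(1+|y|^2)=8\pi$, formulas \eqref{inner} and \eqref{tails} give
\[
\int_\Omega VW_i\,dx=8\pi(-4\log\delta_i+8\pi\mathcal R_i-2)+\sfe=8\pi(2\Lambda+2\log8-2-8\pi\mathcal R_i)+\sfe .
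\]
This proves $\Theta_0=\sfe$.

Let $\partial=\partial/\partial\xi_{ik}$. Differentiating the constraints in \eqref{projected}, we find
\[
\partial\mathcal K=\sum_{j,l}c_{jl}\int\zeta_{jl}\,\partial u=-\sum_{j,l}c_{jl}\int u\,\partial\zeta_{jl}.
\]
The functions $\zeta_{jl}$ depend on $\xi$ through their centers and their scales. We have $|\partial\log\delta_j|\le\sfp$, $\|\delta_j\partial_{\delta_j}\zeta_{jl}\|_{L^1}\le C$ and $\|u\|_\infty\le\sfp$. Therefore
\begin{equation}\label{dK}
\partial\mathcal K=\sum_lc_{il}\int u\,\partial_{x_k}\zeta_{il}\,dx+O(\sfp|c|).
\end{equation}
By \eqref{inner}, $u(\xi_i+\delta_iy)=-2\log(1+|y|^2)+\text{const}+\sfe$ for $|y|\le1$. So, with $\kappa_0=4\int\zeta_1z_1>0$, equation \eqref{dK} gives
\[
\partial\mathcal K=\kappa_0\frac{c_{ik}}{\delta_i}+\sfe\max_{j,l}\frac{|c_{jl}|}{\delta_j}.
\]
Thus $\nabla\mathcal K=0$ implies $c=0$.

It remains to estimate $\nabla\Theta_0$. Multiply \eqref{projected} by $\partial_{x_k}u$ and integrate over $B=B_r(\xi_i)$, with outer normal $n$:
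\[
-\sum_lc_{il}\int u\,\partial_{x_k}\zeta_{il}\,dx=\int_{\partial B}\Big(\frac12|\nabla u|^2n_k-\partial_nu\,\partial_{x_k}u-\lambda e^un_k\Big)ds .
\]
Put $w=-4\log|x-\xi_i|+\psi_i$. In the annulus $r/2<|x-\xi_i|<2r$, the quantities $u-w$, $\Delta(u-w)$ and $\lambda e^u$ are all $\sfe$. Hence $\nabla u=\nabla w+\sfe$ on $\partial B$. As $\psi_i$ is harmonic in $B$, the boundary integral equals
\[
\frac4r\int_{\partial B}\partial_{x_k}\psi_i\,ds+\sfe=8\pi\,\partial_{x_k}\psi_i(\xi_i)+\sfe=64\pi^2\,\partial\F+\sfe .
\]
Inserting this in \eqref{dK} gives $\partial\mathcal K=-64\pi^2\partial\F+\sfe$.
\end{proof}

\section{Existence of solutions with many bubbles}\label{s4}
Throughout this section, $U=G\nu$ is a fixed stationary potential of mass one. Recall that
\begin{equation}\label{gradF}
\nabla_i\F=\nabla_xH(\xi_i,\xi_i)+\sum_{j\ne i}\nabla_xG(\xi_i,\xi_j).
\end{equation}
We use the truncated kernel $G_s(x,y)=G(x,y)\min\{1,|x-y|/s\}$. It is continuous on $\overline\Omega\times\overline\Omega$, vanishes on the diagonal, and satisfies $0\le G_s\le G$.

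\subsection{A priori estimates for the interaction function}

\begin{lemma}\label{apriori}
Let $\xi\in\M$ and $b=1+\max_i|\nabla_i\F(\xi)|$. For all $i$ and all $r>0$,
\[
d(\xi_i)\ge\frac1{Cb},\qquad \#\{j\ne i:|\xi_j-\xi_i|\le r\}\le Cm\sqrt{br},
\]
where $C$ depends only on $\Omega$. In particular, $|\xi_i-\xi_j|\ge(Cm^2b)^{-1}$ for $i\neq j$.
\end{lemma}
\begin{proof}
Let $\varsigma$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Fix $a>0$ so small that $\varsigma$ is smooth, with $8a|D^2\varsigma|<1$, on $\{|\varsigma|\le5a\}$. Let $x=\xi_i$ be a point of the configuration nearest to $\partial\Omega$, and assume $d=d(x)\le a$. Put $p=x-(a+d)\nabla d(x)$, so that $B_a(p)$ is an exterior tangent disc. The cap $D=\Omega\cap B_{a+d}(p)$ contains no point $\xi_j$.

Let $z^*$ be the reflection of $z$ in $\partial B_{a+d}(p)$. For $z\in\Omega\cap B_{4a}(p)$, Taylor's formula and $\varsigma(p)=-a$ give $\nabla\varsigma(z)\cdot(z-p)>0$. Hence $z^*\in\Omega$ for all $z\in D$.

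For $j\neq i$, the function $G(z^*,\xi_j)-G(z,\xi_j)$ is superharmonic and bounded below in $D$. It vanishes on the circular part of $\partial D$ and is nonnegative on the rest, so it is nonnegative in $D$. Differentiating at $x$ gives $\nabla_xG(x,\xi_j)\cdot\nabla d(x)\ge0$. By \eqref{gradF} and \eqref{robin}, $|\nabla_i\F|\ge1/(8\pi d)$ if $d$ is small. This proves the first bound.

From \eqref{green} and \eqref{gradF}, we now have, for every $k$,
\[
\Big|\sum_{j\ne k}\frac{\xi_k-\xi_j}{|\xi_k-\xi_j|^2}\Big|\le Cmb .
\]
Fix any $i$, and let $X_k$ be the point of $\overline{B_r(0)}$ nearest to $\xi_k-\xi_i$. Multiply by $X_k$, sum over $k$ and symmetrize:
\[
\sum_{j\ne k}\frac{(X_k-X_j)\cdot(\xi_k-\xi_j)}{|\xi_k-\xi_j|^2}\le Cm^2br .
\]
Every term is nonnegative, because projection onto a convex set is a monotone map. A term equals one if both points lie in $\overline{B_r(\xi_i)}$. If this disc contains $n$ points, then $n(n-1)\le Cm^2br$.
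\end{proof}

\subsection{A linking family}
Use the rectangles of Lemma~\ref{rect}. For large $m$, choose integers $m_e$ with $\sum_em_e=m$ and $|m_e-2L_em|\le1$. Divide $S_e$ into $m_e$ vertical strips of equal width. Number all the strips from $1$ to $m$, and let $w_i$ and $2h_i$ be the width and height of the $i$th strip. Then
\begin{equation}\label{widths}
w_i=\frac{1+o(1)}{2m},\qquad \frac1m\sum_ih_i\to I(\nu)\qquad\text{as }m\to\infty.
\end{equation}
Let $T_m\subset\M$ be the set of configurations in which $\xi_i$ lies on the central vertical line of the $i$th strip. It is parametrized by the heights $y_i\in(-h_i,h_i)$.

\begin{lemma}\label{link}
The following hold, with error terms that are uniform as $m\to\infty$.

\textup{(i)} For $\xi\in T_m$,
\[
\frac{2}{m^2}\F(\xi)\le I(\nu)-\frac1m\sum_i\frac{y_i^2}{h_i}+o(1).
\]
For fixed $m$, we have $\F(\xi)\to-\infty$ on $T_m$ as $\max_i|y_i|/h_i\to1$.

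\textup{(ii)} Let $T'=\{|y_i|\le a_i\text{ for all }i\}\subset T_m$, where $0<a_i<h_i$. If $\sigma:T'\to\M$ is homotopic to the inclusion relative to $\partial T'$, then
\[
\max_{T'}\frac2{m^2}\F\circ\sigma\ge I(\nu)-o(1).
\]
\end{lemma}
\begin{proof}
(i) Flat distances in $\overline\Omega$ are at most $C$ times Euclidean distances. Suppose that $\xi_j\in S_e$ is within flat distance $r$ of $\xi_i$. Then its $x$-coordinate is within $r$ of $0$ or $L_e$, or else $\xi_i\in S_e$ and the two $x$-coordinates differ by at most $r$. Therefore
\[
\#\{j\neq i:|\xi_j-\xi_i|\le r\}\le Cmr\qquad\text{for all }r>0.
\]
In particular the points are separated by $c/m$, so the last assertion of (i) follows from \eqref{robin}. The same count and \eqref{green} give, for small $s$,
\[
\frac2{m^2}\F(\xi)\le\iint G_s\,d\nu_\xi\,d\nu_\xi+Cs\log\frac1s+\frac Cm .
\]

Let $\mu_i$ be the uniform probability measure on the horizontal segment through $\xi_i$ in the $i$th strip, and let $\mu=\frac1m\sum_i\mu_i$. These segments shrink uniformly as $m\to\infty$. So for fixed $s$, the double integral above is at most $I(\mu)+o(1)$.

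A function $\psi$ on $[-h,h]$ that vanishes at both ends satisfies $\psi(y)^2\le\frac{h^2-y^2}{2h}\int\psi'^2$. For $\psi\in C_c^\infty(\Omega)$, conformal invariance of the Dirichlet integral thus gives
\[
\Big(\int\psi\,d\mu_i\Big)^2\le\frac{h_i^2-y_i^2}{2h_iw_i}\int_{i\text{th strip}}|\nabla\psi|^2 .
\]
The strips are disjoint, and $I(\mu)=\sup\{(\int\psi\,d\mu)^2:\|\nabla\psi\|_{L^2}\le1\}$. Hence
\[
I(\mu)\le\frac1{m^2}\sum_i\frac{h_i^2-y_i^2}{2h_iw_i}.
\]
Use \eqref{widths}, and then let $s\to0$.

(ii) Lift each central line to the universal cover of $\Omega$. Lift the components $\sigma_i$ along the homotopy, so that $\widetilde\sigma_i$ agrees with the lifted inclusion on $\partial T'$. Let $O_i$ be the component of $\{\widetilde U<h_i\}$ that contains the lower half of the $i$th lifted line. Define a continuous function by
\[
f_i=\widetilde U-h_i\quad\text{on }O_i,\qquad f_i=|\widetilde U-h_i|\quad\text{elsewhere}.
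\]
By Lemma~\ref{rect}(iii), $f_i\circ\widetilde\sigma_i$ is negative on the face $y_i=-a_i$ and positive on the face $y_i=a_i$. The Poincar\'e--Miranda theorem gives $\xi\in\sigma(T')$ with $U(\xi_i)=h_i$ for all $i$.

These configurations lie in a fixed compact subset of $\Omega$. Let $\nu'$ be any weak limit of their measures $\nu_\xi$ as $m\to\infty$. By \eqref{widths}, $\int U\,d\nu'=I(\nu)$. The Cauchy--Schwarz inequality for $I$ then gives $I(\nu')\ge I(\nu)$. Finally, replacing $G$ by $\min\{G,L\}$ and letting $L\to\infty$ shows that $\liminf2\F(\xi)/m^2\ge I(\nu')$ along the same subsequence.
\end{proof}

\subsection{Localization of the critical point}
Call $\Theta\in C_c^\infty(\M)$ \emph{admissible} if $|\Theta|\le1$ and $|\nabla_i\Theta|\le1$ for all $i$. For such $\Theta$, set
\[
\mathcal E=\frac2{m^2}(\F+\Theta),\qquad F_i=\frac1m\nabla_i(\F+\Theta),\qquad \|F\|^2=\frac1m\sum_i|F_i|^2 .
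\]
The next estimate concerns the set $\Sigma$ in \eqref{Sigma}. It is essential that it has no additive error term.

\begin{lemma}\label{shell}
There are $\eta_1,m_1,C>0$ such that, if $m\ge m_1$, $\Theta$ is admissible and $\dd(\nu_\xi,\nu)\le\eta_1$, then
\[
\nu_\xi(\Sigma)\le C\|F(\xi)\|^2 .
\]
\end{lemma}
\begin{proof}
Fix $s>0$ with $\dist(\Sigma,Z\cup\supp\nu\cup\partial\Omega)>3s$. Put
\[
\Sigma^k=\{x:\dist(x,\Sigma)\le2^{-k}s\},\qquad n_k=\nu_\xi(\Sigma^k).
\]
Then $|\nabla U|\ge c_0>0$ on $\Sigma^0$. The $2s$-neighborhood of $\Sigma$ has $\nu_\xi$-measure at most $C\eta_1$.

Let $k\ge0$ and $\xi_i\in\Sigma^{k+1}$, and split the sum in \eqref{gradF} according to the position of $\xi_j$. Let $\beta$ be a Lipschitz cutoff that vanishes on $\Sigma^0$ and equals one outside the $2s$-neighborhood. Testing $\nu_\xi-\nu$ with $\beta\,\nabla_xG(\xi_i,\cdot)$ shows that the points outside $\Sigma^0$ contribute $\nabla U(\xi_i)+O(\eta_1)$ to $F_i$. For $l<k$, the points of $\Sigma^l\setminus\Sigma^{l+1}$ are at distance at least $2^{-l-2}s$ from $\xi_i$, so they contribute $O(2^ln_l)$. For the points of $\Sigma^k$, the regular part $H$ contributes $O(\eta_1)$. Thus
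\begin{equation}\label{force}
F_i=\nabla U(\xi_i)-\frac1{2\pi m}\sum_{j\ne i,\ \xi_j\in\Sigma^k}\frac{\xi_i-\xi_j}{|\xi_i-\xi_j|^2}
+O\Big(\eta_1+\frac1m+\sum_{l<k}2^ln_l\Big).
\end{equation}
Choose $\tau>0$ small. If $\eta_1$ and $1/m_1$ are small, and if $n_l\le\tau4^{-l}$ for all $l<k$, then the last term is at most $c_0/2$ in norm.

Let $\chi$ be a cutoff with $0\le\chi\le1$, equal to one on $\Sigma^{k+2}$ and zero outside $\Sigma^{k+1}$, with $\operatorname{Lip}\chi\le C2^k$. Multiply \eqref{force} by $\frac1m\chi(\xi_i)\nabla U(\xi_i)$ and sum over $i$. After symmetrization, the singular sum is bounded by $C2^kn_k^2$. Hence
\[
\frac{c_0^2}2\int\chi\,d\nu_\xi\le C\|F\|\Big(\int\chi\,d\nu_\xi\Big)^{1/2}+C2^kn_k^2 ,
\]
and therefore
\begin{equation}\label{iter}
n_{k+2}\le C_1\|F\|^2+C_12^kn_k^2,
\end{equation}
with $C_1$ independent of $\tau$ and $k$.

Decrease $\tau$ so that $32C_1\tau\le1$, and then $\eta_1$ so that $n_0\le\tau/4$. By induction, \eqref{iter} gives $n_k\le\tau4^{-k}$ for $k=0,1$ and for every $k\ge2$ with $C_1\|F\|^2\le\frac12\tau4^{-k}$. If this inequality holds for all $k\ge2$, then $\nu_\xi(\Sigma)=0$. Otherwise, let $k\ge2$ be the first index at which it fails. Then $\nu_\xi(\Sigma)\le n_{k-1}\le8C_1\|F\|^2$.
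\end{proof}

\begin{lemma}\label{limit}
Consider a sequence with $m\to\infty$, $\Theta$ admissible and $\|F(\xi)\|\to0$. Assume that $\nu_\xi\rightharpoonup\nu'$, where $\nu'$ has compact support in $\Omega$. Then $G\nu'$ is stationary and $I(\nu')\le\liminf\mathcal E(\xi)$.
\end{lemma}
\begin{proof}
The function $w(z)=-4\pi\sum_j\partial_zG(z,\xi_j)$ is meromorphic in $\Omega$. Near $\xi_i$,
\[
w=\frac1{z-\xi_i}+r_i+O(z-\xi_i),\qquad |r_i|=2\pi|\nabla_i\F| .
\]
Consequently,
\[
\frac1{m^2}\Big(w^2+w'-\sum_i\frac{2r_i}{z-\xi_i}\Big)
\]
is holomorphic in $\Omega$. We examine its three terms.

Since $w/m\to-4\pi\partial_zG\nu'$ in $L^{3/2}$, the first term converges to $16\pi^2(\partial_zG\nu')^2$ in $L^{3/4}$. On compact sets, $\int|w'|^{3/4}\le Cm$ by subadditivity, so the second tends to zero in $L^{3/4}_{\rm loc}$. The third tends to zero in $L^1$, because $m^{-2}\sum_i|r_i|\le C(\|F\|+1/m)$. Hence $(\partial_zG\nu')^2$ is holomorphic.

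By Lemma~\ref{apriori}, $d(\xi_i)\ge cm^{-3/2}$. So \eqref{green} gives $H(\xi_i,\xi_i)\ge-C\log m$. The energy inequality now follows by replacing $G$ with $\min\{G,L\}$ and letting $L\to\infty$.
\end{proof}

\begin{proposition}\label{crit}
For every $\eta>0$ there is $m_0$ such that, if $m\ge m_0$ and $\Theta$ is admissible, then $\F+\Theta$ has a critical point $\xi$ with $\dd(\nu_\xi,\nu)\le\eta$.
\end{proposition}
\begin{proof}
We may assume $\eta\le\min\{\eta_0,\eta_1\}$. Suppose that the statement fails along a sequence $m\to\infty$, so that $F\ne0$ on
\[
\mathcal N=\{\xi\in\M:\dd(\nu_\xi,\nu)\le\eta\}.
\]

\emph{Step 1. The descending flow.} Consider
\[
\dot\xi_i=-\frac{F_i}{2\|F\|^2},\qquad\text{so that}\qquad \frac d{dt}\mathcal E=-1 .
\]
The measure $\nu_\xi$ moves with $\dd$-speed at most $1/(2\|F\|)$. Let $s(\xi)$ be the minimum of all the numbers $d(\xi_i)$ and $|\xi_i-\xi_j|$. By Lemma~\ref{apriori}, $1/s\le C_m(1+\|F\|)$. Hence $\{\|F\|\le1\}$ is compact, and $\|F\|\ge c_m>0$ on $\mathcal N$. It follows that $|\frac d{dt}\log s|\le C_m$ in $\mathcal N$. So a trajectory exists for as long as it stays in $\mathcal N$.

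\emph{Step 2. Some trajectory leaves $\mathcal N$ quickly.} By Lemma~\ref{link}, we can choose $\epsilon_m\downarrow0$ and boxes $T'\subset T_m$ with three properties:
\[
\mathcal E\le I(\nu)+\epsilon_m\ \text{ on }T',\qquad
\mathcal E<I(\nu)-\epsilon_m\ \text{ on }\partial T',\qquad
\max_{T'}\mathcal E\circ\sigma>I(\nu)-\epsilon_m ,
\]
the last for every $\sigma$ as in Lemma~\ref{link}(ii). At points of $T'$ where $\mathcal E\ge I(\nu)-\epsilon_m$, Lemma~\ref{link}(i) gives $\frac1m\sum_iy_i^2=o(1)$. At those points, therefore, $\dd(\nu_\xi,\nu)=o(1)$.

Flow each $\xi\in T'$ for the time $(\mathcal E(\xi)-I(\nu)+\epsilon_m)_+$, which is at most $2\epsilon_m$. If all nonconstant trajectories stayed in $\mathcal N$, we would obtain a map $\sigma$ with $\mathcal E\circ\sigma\le I(\nu)-\epsilon_m$, contradicting the third property. So some trajectory starts at a point $\xi^0$ with $\nu_{\xi^0}\rightharpoonup\nu$ and reaches $\{\dd(\nu_\xi,\nu)=\eta\}$ within time $2\epsilon_m$. By the speed bound, before or at its first arrival it passes through a point $\xi'$ with
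\[
\frac\eta2\le\dd(\nu_{\xi'},\nu)\le\eta,\qquad \|F(\xi')\|\le\frac{2\epsilon_m}\eta,\qquad \mathcal E(\xi')\le I(\nu)+\epsilon_m .
\]
Passing to a subsequence, let $\nu_{\xi'}\rightharpoonup\nu'$ on $\overline\Omega$.

\emph{Step 3. Conservation of mass between levels.} Lemma~\ref{shell} gives $\nu'(\operatorname{int}\Sigma)=0$. Let $f$ be smooth, with $f=0$ below $\tau_j-\kappa$ and $f=1$ above $\tau_j+\kappa$. Along the trajectory from $\xi^0$ to $\xi'$, the Cauchy--Schwarz inequality and Lemma~\ref{shell} give
\[
\Big|\frac d{dt}\int f(U)\,d\nu_\xi\Big|\le\frac{C\,\nu_\xi(\Sigma)^{1/2}}{\|F\|}\le C .
\]
The elapsed time tends to zero, so $\nu'\{U>\tau_j\}=\nu\{U>\tau_j\}$ for all $j$. For $j=1$ this number is one, so $\nu'$ has compact support in $\Omega$.

By Lemma~\ref{limit}, $G\nu'$ is stationary and $I(\nu')\le I(\nu)$. Lemma~\ref{rigid} now gives $\nu'=\nu$, which contradicts $\dd(\nu',\nu)\ge\eta/2$.
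\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemma~\ref{apriori}, there is $d_0>0$ such that every configuration with $\max_i|\nabla_i\F|\le1$ satisfies
\begin{equation}\label{good}
d(\xi_i)\ge2d_0,\qquad |\xi_i-\xi_j|\ge cm^{-2},\qquad \#\{j\neq i:|\xi_j-\xi_i|\le r\}\le Cm\sqrt r .
\end{equation}
For such a configuration and small $s$,
\[
\frac{\mathcal R_i(\xi)}m\le\int G_s(\xi_i,y)\,d\nu_\xi(y)+C\sqrt s\log\frac1s+\frac Cm .
\]
Recall that $G_s$ is continuous and that $\int G_s(x,y)\,d\nu(y)\le\max U$. Fix $s$ small, then decrease $\eta$ and take $m_0$ large. We obtain
\begin{equation}\label{heights}
\mathcal R_i(\xi)\le\Big(1+\frac\theta2\Big)m\max U\qquad\text{whenever also }\dd(\nu_\xi,\nu)\le\eta\text{ and }m\ge m_0 .
\end{equation}
Increase $m_0$ so that Proposition~\ref{crit} applies.

Apply Sections~\ref{s23} and~\ref{s3} with this $d_0$, with $\vartheta=\theta/4$, and with $A=1/(8\pi\max U)$. Consider the compact set
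\[
\mathcal D'=\big\{d(\xi_i)\ge2d_0,\ \ |\xi_i-\xi_j|\ge2\Lambda^{-3},\ \ 8\pi\mathcal R_i\le(1-\theta/2)\Lambda\ \text{ for all }i,\ j\ne i\big\}\subset\mathcal D .
\]
Since $|\nabla\mathcal R_i|\le\sfp$ on $\mathcal D$, the distance from $\mathcal D'$ to $\partial\mathcal D$ is at least $\Lambda^{-C}$. So there is $\chi\in C_c^\infty(\mathcal D)$ with $0\le\chi\le1$, $\chi=1$ near $\mathcal D'$, and $|\nabla\chi|\le\sfp$. By Proposition~\ref{energy}, $\Theta=\chi\Theta_0$ is admissible for small $\lambda$.

Proposition~\ref{crit} gives a critical point $\xi$ of $\F+\Theta$ with $\dd(\nu_\xi,\nu)\le\eta$. There $|\nabla_i\F|\le1$ for all $i$. Hence \eqref{good}, \eqref{heights} and the upper bound on $m$ show that $\xi\in\mathcal D'$ for small $\lambda$. Thus $\nabla\mathcal K(\xi)=0$, and $u_\xi$ solves \eqref{P}. The stated form and estimates follow from \eqref{proj} and Proposition~\ref{nonlin}.
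\end{proof}

\section{Qualitative properties of solutions with large mass}\label{s5}

\subsection{Classification of the limits}
We use a classical consequence of the method of moving planes and the Kelvin transform in dimension two~\cite{DLN,NS}. There are $d_1,c_1>0$, depending only on $\Omega$, such that every solution of \eqref{P} satisfies $|\{u\ge u(x)\}|\ge c_1$ whenever $d(x)<d_1$. Hence
\begin{equation}\label{collar}
\lambda e^{u(x)}\le\frac{\rho(u)}{c_1}\qquad\text{for }d(x)<d_1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T2}]
(i) Along a subsequence, the measures $\lambda_ke^{u_k}dx/\rho_k$ converge weakly to some $\nu$. By \eqref{collar}, $\nu$ is a probability measure on $\Omega$ with bounded density in $\{d<d_1\}$. Moreover, $u_k/\rho_k\to U=G\nu$.

Equation \eqref{P} implies that $(\partial_zu_k)^2-2\partial_z^2u_k$ is holomorphic. By the weak type $(1,1)$ Calder\'on--Zygmund estimate, $\partial_z^2u_k/\rho_k$ is locally bounded in weak $L^1$, and hence in $L^{3/4}$. Therefore
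\[
\frac{(\partial_zu_k)^2-2\partial_z^2u_k}{\rho_k^2}\longrightarrow(\partial_zU)^2\qquad\text{in }L^{3/4}_{\rm loc},
\]
and $(\partial_zU)^2$ is holomorphic. By Lemma~\ref{local}, $\nu$ is carried by a set of zero area. It must then vanish in $\{d<d_1\}$, so $U$ is stationary.

For every disc $B\subset\Omega$, Jensen's inequality gives
\[
\frac1{|B|}\int_Bu_k\,dx\le\Lambda_k+\log\frac{\rho_k}{|B|}.
\]
Divide by $\rho_k$ and let $k\to\infty$. Since $B$ is arbitrary, $\max U\le\liminf\Lambda_k/\rho_k$.

(ii) Suppose $u_k/\Lambda_k\to U\not\equiv0$. Then $\rho_k/\Lambda_k$ is bounded away from zero, so $\rho_k\to\infty$. By (i), along a subsequence, $u_k/\rho_k$ tends to a stationary potential $U_1$ and $\rho_k/\Lambda_k\to t\le1/\max U_1$. Thus $U=tU_1$ is stationary and $U\le1$.

Conversely, let $U\le1$ be stationary of mass $t$. Apply Theorem~\ref{T1} to $U/t$, with $m=\lfloor(1-\theta)t\Lambda/8\pi\rfloor$, and let $\theta,\eta\to0$ slowly enough as $\lambda\to0$. The resulting solutions satisfy $\rho(u_\lambda)/\Lambda\to t$, and $u_\lambda-8\pi mG\nu_\xi\to0$ in $L^1$. Hence $u_\lambda/\Lambda\to U$ in $L^1$. The Laplacians of $u_\lambda/\Lambda$ are bounded in $L^1$, so the convergence also holds in $W_0^{1,p}$ for $p<2$.
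\end{proof}

\subsection{The maximal mass}
We need the following classical theorem (see~\cite{HM} and~\cite[\S21]{St}). On a closed Riemann surface of genus at least two, take disjoint simple closed curves that are noncontractible and pairwise nonhomotopic, and assign a positive number to each. There is a unique holomorphic quadratic differential whose regular trajectories are closed and fill cylinders with these homotopy classes and these heights.

\begin{proof}[Proof of Theorem~\ref{T3}]
If $g=1$, let $U_*=2\min\{\omega,1-\omega\}$, where $\omega$ is the harmonic measure of $\gamma_0$. If $g\ge2$, apply the theorem above on the double of $\Omega$, with the curves $\gamma_0,\dots,\gamma_g$ and all heights equal to $2$. By uniqueness, the differential is symmetric under the reflection of the double, so each $\gamma_i$ is the central circle of its cylinder. Let $U_*$ be the distance to $\partial\Omega$ in the associated flat metric.

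In both cases, $U_*$ is harmonic in $g+1$ ring domains, one along each $\gamma_i$. It equals one on their complement $K_*$. The set $K_*$ is a graph and a deformation retract of $\Omega$, so it is a separating continuum, and $U_*$ is its capacitary potential. The function $(\partial_zU_*)^2$ is holomorphic by construction. Thus $U_*$ is stationary, and its mass and its Dirichlet integral both equal $\capa(K_*)$.

Now let $U=G\nu$ be any stationary potential, and let $K$ be any separating continuum, with capacitary potential $U_K$. The component of $\Omega\setminus K$ adjacent to $\gamma_i$ is a ring domain, in which the level curves of $U_K$ are homotopic to $\gamma_i$. The level curves of $U$ near $\gamma_i$ have flat length equal to the flux of $\nabla U$ through $\gamma_i$, and these fluxes add up to $\nu(\Omega)$. So \eqref{length} and the coarea formula give
\begin{equation}\label{extremal}
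\nu(\Omega)\le\int_\Omega|\nabla U|\,|\nabla U_K|\,dx\le I(\nu)^{1/2}\capa(K)^{1/2}.
\end{equation}
Taking $U=U_*$ shows that $\capa(K_*)\le\capa(K)$. Hence $\capa(K_*)=\mathcal C(\Omega)$.

Taking $K=K_*$ and using $I(\nu)\le\nu(\Omega)\max U$, we find
\[
\nu(\Omega)\le\mathcal C(\Omega)\max U .
\]
With Theorem~\ref{T2}(i), this proves $\limsup M(\lambda)/\Lambda\le\mathcal C(\Omega)$. The solutions constructed in the proof of Theorem~\ref{T2}(ii) for $U=U_*$ give $\liminf M(\lambda)/\Lambda\ge\mathcal C(\Omega)$.

Finally, assume $\rho(u_\lambda)/\Lambda\to\mathcal C(\Omega)$. By Theorem~\ref{T2}(i), every sequence $\lambda\to0$ has a subsequence along which $u_\lambda/\Lambda$ converges to a stationary potential $U\le1$ of mass $\mathcal C(\Omega)$. Then $I(\nu)\le\mathcal C(\Omega)$, so equality holds throughout \eqref{extremal} with $K=K_*$. Therefore $|\nabla U|=|\nabla U_*|$, and Lemma~\ref{rect}(ii) gives $U=U_*$.
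\end{proof}

\begin{proof}[Proof of Corollary~\ref{C4}]
Stationary potentials and capacities are conformally invariant, so we may work on the flat cylinder $(\R/2\pi\mathbb Z)\times(0,\log R)$. If $U$ is stationary, then $(\partial_zU)^2$ is holomorphic and real on the boundary, and hence constant. By Lemma~\ref{rect}(ii), $U$ is a multiple of $U_*=2\min\{\omega,1-\omega\}$. The Dirichlet integral of $U_*$ is $8\pi/\log R$. The conclusion follows from Theorems~\ref{T2} and~\ref{T3}, the case $t=0$ being given by the minimal solutions.
\end{proof}

\end{document}
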